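\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bZ}{\mathbb{Z}}\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}

\title[A Jordan--H\"older theorem for quasi-monomial actions]
{A Jordan--H\"older theorem for quasi-monomial actions and birational invariants of algebraic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/k$ be a Galois extension of characteristic zero with finite group $G$.
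Voskresenskii classified the $k$-tori split by $K$ up to stable birational equivalence.
We study birational equivalence itself for tori whose character lattices are built from a
\emph{long} representation of $G$, for example a spin representation.
This class is closed under subtori, quotients and extensions.
We prove that every rationally connected fibration of such a torus belongs to a tower of
quasi-monomial actions, and that any two such towers are connected by splitting and merging steps.
Consequently the isogeny class, the order of the Picard group and, over number fields,
the Tamagawa number are birational invariants within the class.
As an application, we construct stably birational tori $T_1$, $T_2$ of the same dimension
such that, for every $n$, the tori $T_1^i\times T_2^{n-i}$ $(0\le i\le n)$ are pairwise non-birational.
Thus, even for a fixed splitting field, there is no range of large dimensions
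in which the stable and the birational classifications agree.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $k$ be a field of characteristic zero.
Two $k$-varieties $X$ and $Y$ are {\it birational} if $k(X)\simeq k(Y)$ over $k$.
They are {\it stably birational} if $X\times\bP^m$ and $Y\times\bP^n$ are birational for some $m,n$.
Stably birational varieties of equal dimension need not be birational \cite{BCSS85}.
This paper concerns the gap between the two notions for the fixed fields of the following actions.

\begin{definition}[{\cite[Definition 1.1]{HKK14}}]
Let $G$ be a finite group acting on a field $K$.
An extension of the action to $K(x_1,\ldots,x_n)$ is {\it quasi-monomial} if
\[
\sigma(x_j)=c_j(\sigma)\prod_{i=1}^n x_i^{a_{ij}(\sigma)},\qquad
c_j(\sigma)\in K^\times,\quad [a_{ij}(\sigma)]\in GL_n(\bZ)
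\]
for all $\sigma\in G$. It is {\it purely quasi-monomial} if every $c_j(\sigma)$ is $1$.
\end{definition}

From now on $K/k$ is a Galois extension with group $G$.
The matrices $[a_{ij}(\sigma)]$ define a $G$-lattice $M$, and hence a $k$-torus $T$ with character lattice $M$.
The fixed field is the function field of a torsor under $T$.
It is $k(T)$ if the action is purely quasi-monomial.

\vspace*{3mm}
{\it Stable classification.}

Choose an exact sequence $0\to M\to P\to Z\to 0$ with $P$ a permutation lattice and $Z$ flabby,
i.e. $\widehat H^{-1}(C,Z)=0$ for all $C\le G$.
The class of $Z$ modulo addition of permutation lattices is denoted by $[M]^{fl}$.

\begin{theorem}[{Voskresenskii, see \cite[Chapter 2]{Vos98}, \cite{CTS77}}]\label{thVos}
Two $k$-tori split by $K$, with character lattices $M$ and $M'$, are stably birational
if and only if $[M]^{fl}=[M']^{fl}$.
\end{theorem}

With this criterion, Hoshi and Yamasaki decided stable rationality in dimensions $4$ and $5$ \cite{HY17}
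and found all stable birational classes in dimensions $3$ and $4$ \cite{HY}.

\vspace*{3mm}
{\it Birational classification.}

No comparable criterion is known for birational equivalence (see \cite[Section 2]{FHY}).
The classical results are in low dimension.

\begin{theorem}[{Voskresenskii \cite{Vos67}, Kunyavskii \cite{Kun87}}]
A torus of dimension at most $2$ is rational.
A torus of dimension $3$ is rational if and only if it is stably rational.
\end{theorem}

Hoshi and Kitayama \cite{HK20} treated three-dimensional actions that are not faithful on $K$.
A basic operation in this subject is to move some of the variables into the field of coefficients,
and to rescale the remaining ones, for instance by Hilbert's Theorem 90
(cf. \cite[Proposition 1.5]{Len74}).
The aim of this paper is to show that, for a class of tori of unbounded dimension,
this operation accounts for all birational maps. We first formalize it.

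\begin{definition}\label{deftower}
A {\it $G$-field} is a finitely generated regular extension $F$ of $K$ with an action of $G$
extending that on $K$.\\
(1) A {\it step} $F/F_1$ is an inclusion of $G$-fields together with a $G$-stable Laurent polynomial ring
$A=F_1[x_1^{\pm1},\ldots,x_n^{\pm1}]$, $n\ge1$, with quotient field $F$.
Thus $G$ acts quasi-monomially on $F_1(x_1,\ldots,x_n)$.
The {\it lattice} of the step is $M=A^\times/F_1^\times$.\\
(2) A {\it tower} of $F$ is a chain of steps $F=F_0\supset F_1\supset\cdots\supset F_r=K$.
Its {\it top step} is $F_0/F_1$.\\
(3) Let $M'\ne0,M$ be a $G$-sublattice with $M/M'$ torsion-free, and put $F'=F_1(x^u:u\in M')$.
{\it Splitting} the step at $M'$ replaces it by the steps $F/F'$ and $F'/F_1$,
with rings $F'A$ and $F_1[x^u:u\in M']$.
The inverse operation is {\it merging}.
Two towers of $F$ are {\it equivalent} if they are connected by finitely many splittings and mergings.
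\end{definition}

Two consecutive steps may admit many different mergings, with non-isomorphic lattices.

\begin{definition}\label{deflong}
A finite-dimensional $\bQ[G]$-module $V$ is {\it long} if\\
(i) some element of $G$ acts on $V$ as $-1$;\\
(ii) whenever $\lambda$ is a linear form on $\mathrm{End}_\bQ(V)$ such that $\sigma\mapsto\lambda(\sigma)$
is a non-zero integer-valued function on $G$, we have $|\lambda(\sigma)|>32$ for some $\sigma$.

A {\it $V$-lattice} is a $G$-lattice that embeds in a direct sum of copies of $V$.
A {\it $V$-torus} is a torus whose character lattice is a $V$-lattice.
A {\it $V$-tower} is a tower all of whose lattices are $V$-lattices.
\end{definition}

A tower equivalent to a $V$-tower is again a $V$-tower.
If $T$ is a $V$-torus, then $K[T]$ defines a $V$-tower of $K(T)$ with one step.
Our main results are as follows.

\begin{theorem}[Jordan--H\"older theorem]\label{thmain1}
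Let $V$ be long and let $F$ be a $G$-field that has a $V$-tower.\\
{\rm (1)} Any two $V$-towers of $F$ are equivalent.\\
{\rm (2)} A $G$-subfield $R\subset F$ occurs in a $V$-tower of $F$ if and only if $F$ is the
function field of a geometrically rationally connected $R$-variety.
In particular, $F^G$ is neither ruled nor the function field of a conic bundle.\\
{\rm (3)} Every Fano $k$-variety with canonical singularities and function field $F^G$ is toric over $K$.
\end{theorem}

\begin{theorem}[Birational invariants]\label{thmain2}
Let $V$ be long and let $T$, $T'$ be birational $V$-tori with character lattices $M$, $M'$.\\
{\rm (1)} $T$ and $T'$ are isogenous, and every birational map between them takes
invariant volume forms to invariant volume forms.\\
{\rm (2)} $|H^1(C,M)|=|H^1(C,M')|$ for every subgroup $C\le G$ with $V^C=0$.
In particular, $|\mathrm{Pic}\,T|=|\mathrm{Pic}\,T'|$.\\
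{\rm (3)} If $k$ is a number field, then $T$ and $T'$ have the same Tamagawa number.
\end{theorem}

Spin representations supply long modules.
Let $\gamma_1,\ldots,\gamma_n$ be anticommuting generators of a real Clifford algebra with $\gamma_i^2=1$.
Let $G_0\subset\mathrm{Spin}(n)$ be generated by the elements
$\tau_{ij}=(1+\gamma_i\gamma_j)/\sqrt2$ $(i\ne j)$.
This group is finite, since its image in $SO(n)$ consists of signed permutation matrices.
Let $V_0$ be the $\bQ$-span of $G_0$, on which $G_0$ acts by left multiplication.

\begin{proposition}\label{prop1}
If $n\ge 2^{2^{28}}$, then $V_0$ is long.
Moreover, for every finite group $H$ and every finite-dimensional $\bQ[H]$-module $U$,
the $\bQ[G_0\times H]$-module $V_0\otimes U$ is long.
\end{proposition}

No attempt has been made to optimize the bound.
The orders in Theorem \ref{thmain2} (2) are multiplicative in products,
and they are not determined by the flabby class and the isogeny class.
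This leads to the following application.

\begin{theorem}\label{thmain3}
There exist a finite group $G$ and $G$-lattices $M_1$, $M_2$ with the following property.
For every Galois extension $K/k$ of characteristic zero with group $G$,
the corresponding $k$-tori $T_1$, $T_2$ are isogenous and stably birational,
but for every $n\ge1$ the tori
\[
T_1^{\,i}\times T_2^{\,n-i}\qquad(0\le i\le n)
\]
are pairwise non-birational.
\end{theorem}

In particular, $T_1^n$ and $T_2^n$ are never birational.
The point of the theorem is that $K/k$ stays fixed.
The number of birational classes inside one stable class and one isogeny class
then grows at least linearly with the dimension.

We do not claim that these tori are stably rational.
Hence this paper does not decide Voskresenskii's conjecture that stably rational tori are rational
\cite[Section 6.2]{Vos98}.

The closest earlier results belong to the theory of birational rigidity.
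Pukhlikov \cite{Puk05} showed that the only rationally connected fibrations on certain products of
Fano varieties are the projections. We borrow his use of inversion of adjunction.
Cheltsov, Dubouloz and Kishimoto \cite{CDK} studied equivariant solidity of toric Fano varieties
for finite groups containing many translations.
In our setting there are no such translations, and a product of tori can have infinitely many fibrations.
We pass from one fibration to another along the boundary of the pseudo-effective cone,
as Hacon and McKernan \cite{HM13} do in the Sarkisov program.
The main new point is Lemma \ref{lemmerge}, which lifts a torus action from the base of a fibration.

The paper is arranged as follows.
Section \ref{seNot} fixes notation.
Section \ref{sePre} bounds the singularities of Laurent polynomials and introduces Fano systems.
Theorems \ref{thmain1} and \ref{thmain2} are proved in Sections \ref{seP1} and \ref{seP2}.
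Proposition \ref{prop1} is proved in Section \ref{seP3}, and Theorem \ref{thmain3} in Section \ref{seP4}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation}\label{seNot}

Until the end of Section \ref{seP2}, $V$ is a fixed long module, and the lattices of all steps are $V$-lattices.

A {\it divisor of $F/R$} is a divisorial valuation of $F$ with value group $\bZ$ that is trivial on $R$.
Its restriction to an intermediate field is zero or a positive multiple of a divisor.
For a non-zero differential form $\omega$ of top degree on $F/R$, put
\[
d_\omega(\nu)=1+\mathrm{ord}_\nu(\omega).
\]
The log discrepancy of $\nu$ on a model $W$ is denoted by $d_W(\nu)$.
Such functions are extended homogeneously to non-negative rational multiples of divisors.
For a finite-dimensional $R$-subspace $L\ne0$ of $F$, put $\nu(L)=\min_{f\in L}\nu(f)$.

Let $F/F_1$ be a step with ring $A$ and lattice $M$, and let $R\subset F_1$.
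In this situation we always take
\begin{equation}\label{eqomega}
\omega=\frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_n}{x_n}\wedge\omega_1,
\end{equation}
where $\omega_1$ is a form of top degree on $F_1/R$.
The non-zero summands of $f=\sum c_ux^u\in A$ are its {\it terms}, and the corresponding $u\in M$ are its
{\it exponents}. For $v\in M^*=\mathrm{Hom}(M,\bZ)$, put
\[
\wid_v(f)=\max\{\langle u-u',\sigma v\rangle: u,u'\text{ exponents of }f,\ \sigma\in G\}.
\]
Newton polytopes add under multiplication.
So $\wid_v(f^j)=j\wid_v(f)$ and $\wid_v(f)\le\wid_v(fg)$ for non-zero $f,g\in A$.
We call $v$ {\it generating} if $Gv$ spans $M^*\otimes\bQ$.

For a divisor $\nu$ of $F/R$, define a valuation $\bar\nu$ by
\[
\bar\nu\Bigl(\sum c_ux^u\Bigr)=\min_u\nu(c_ux^u).
\]
We call $\nu$ {\it monomial} if $\nu=\bar\nu$.
Up to a positive factor, a monomial divisor is given on terms by one of the formulas
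\[
\nu_v(cx^u)=\langle u,v\rangle,\qquad \nu_{D,w}(cx^u)=D(c)+\langle u,w\rangle,
\]
where $0\ne v\in M^*$, $w\in M^*\otimes\bQ$, and $D$ is a divisor of $F_1/R$.

A {\it prime of $A$} is the divisor defined by a prime element $\pi\in A$.
Fix distinct prime numbers $p_1,\ldots,p_n$ and put
\begin{equation}\label{eqphi}
\varphi_\pi=\pi(p_1x_1,\ldots,p_nx_n)/\pi(x_1,\ldots,x_n).
\end{equation}
Since $\pi$ has at least two terms, $\varphi_\pi$ has a simple pole at $\pi$.
It has no pole at any other prime of $A$, and $\nu(\varphi_\pi)=0$ for every monomial $\nu$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sePre}

\subsection{Singularities of Laurent polynomials}

The next argument is a toric analogue of continuous global generation on abelian varieties \cite{PP03},
and of the computation of test ideals by Frobenius roots \cite{BMS08}.

\begin{lemma}\label{lemlct}
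Let $\kappa$ be a field of characteristic zero and $M$ a free abelian group of finite rank.
Let $0\ne f\in\kappa[M]$ have Newton polytope $\Delta$.
If $c>0$ is rational and $c(\Delta-\Delta)\cap M=\{0\}$, then $(\Spec\kappa[M],c\dv f)$ is klt.
\end{lemma}
\begin{proof}
We may assume that $\kappa$ is algebraically closed.
Choose a smooth projective toric compactification $X$ and a toric divisor $D$ on it whose polytope is $\Delta$.
Let $H$ be a very ample toric divisor.
For a positive integer $N$ with $cN\in\bZ$, put $f_N=f(x_1^N,\ldots,x_n^N)$ and $Z_N=\dv f_N+ND\ge0$.
By Nadel vanishing and Castelnuovo--Mumford regularity \cite[Proposition 9.4.26]{Laz04}, the sheaf
\[
\cO_X\bigl(K_X+cND+(n+1)H\bigr)\otimes\mathcal J(cZ_N)
\]
is globally generated.
So the multiplier ideal $J_N\subset\kappa[M]$ of $c\dv f_N$ is generated by Laurent polynomials with exponents
in the polytope $\Delta_N$ of $K_X+cND+(n+1)H$.
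For $N$ large, $\Delta_N/N$ lies in any given neighborhood of $c\Delta$.

The ideal $J_N$ is stable under translation by $N$-torsion points.
We may therefore choose generators each of which has all its exponents congruent modulo $NM$.
For $N$ large, the hypothesis forces these generators to be monomials.
Hence $J_N=\kappa[M]$.
The $N$th power map is \'etale and surjective, so the lemma follows.
\end{proof}

\begin{lemma}\label{lemval}
Let $F/F_1$ be a step, $R\subset F_1$, and $\nu$ a divisor of $F/R$.\\
{\rm (1)} $\bar\nu$ is a non-negative integer multiple of a divisor, and
$d_\omega(\bar\nu)=d_{\omega_1}(\nu|_{F_1})$.\\
{\rm (2)} $\delta(\nu):=d_\omega(\nu)-d_\omega(\bar\nu)$ is a non-negative integer,
which is $0$ only if $\nu$ is monomial.
The primes of $A$ are exactly the $\nu$ with $\bar\nu=0$ and $\delta(\nu)=1$.\\
{\rm (3)} If $f\in A$ and $c$ satisfy the hypothesis of Lemma \ref{lemlct}, then
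$\nu(f)\le\bar\nu(f)+\delta(\nu)/c$.
\end{lemma}
\begin{proof}
If $\bar\nu=0$, then $\nu$ has a center on the smooth $F_1$-variety $\Spec A$, with log discrepancy $\delta(\nu)$.
In this case (1) and (2) are clear, and (3) follows from Lemma \ref{lemlct}.

Assume $\bar\nu\ne0$.
Let $O$ be the valuation ring of $\nu|_{F_1}$, with residue field $\kappa$ and uniformizer $t$.
If $\nu|_{F_1}=0$, then $O=\kappa=F_1$, and $t$ is to be omitted below.
Choose a basis $s,y_1,\ldots,y_q$ of the group of Laurent monomials in $t,x_1,\ldots,x_n$
with $\nu(s)>0$ and $\nu(y_i)=0$.
Write $t=s^jy^b$, so that $j>0$. Put
\[
B=O[s,y^{\pm1}]/(t-s^jy^b),\qquad \Sigma=\{s=0\}=\Spec\kappa[y^{\pm1}].
\]
Then $B$ is regular, $B[1/s]=A$, and $\nu$ has a center on $\Sigma$.

Each term of a non-zero $f\in A$ is a unit of $O$ times a monomial in $s$ and $y$,
and distinct terms give distinct monomials.
Hence $\bar\nu=\nu(s)\,\mathrm{ord}_\Sigma$.
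Choose $e\in\bZ$ such that $t^{-e}\omega_1$ has a simple pole along $t=0$.
Then $t^{-e}\omega$ generates the log canonical sheaf of $(\Spec B,\Sigma)$ along $\Sigma$.
This proves (1), and shows that $\delta(\nu)$ is the log discrepancy of $\nu$ for this pair.
Since $\Sigma$ is a smooth divisor, (2) follows.

Write $f=s^ig$ with $g\in B$ and $g|_\Sigma\ne0$.
The lattice of monomials in $y$ injects into $M$.
Under this injection, differences of exponents of $g|_\Sigma$ go to differences of exponents of $f$.
So $(\Sigma,c\dv g|_\Sigma)$ is klt by Lemma \ref{lemlct}.
By inversion of adjunction \cite[Theorem 5.50]{KM98}, $(\Spec B,\Sigma+c\dv g)$ is log canonical near $\Sigma$.
Thus $c\,\nu(g)\le\delta(\nu)$, which is (3).
\end{proof}

\begin{corollary}\label{corwd}
In Lemma \ref{lemval}, let $M'\subset M$ be a $G$-sublattice with $M/M'$ torsion-free,
and let $v\in M'^*$ be generating. For every non-zero $f\in A$ with exponents in $M'$,
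\[
\nu(f)\le\bar\nu(f)+\frac{\wid_v(f)}{32}\,\delta(\nu).
\]
\end{corollary}
\begin{proof}
If $\wid_v(f)=0$, then $f$ is a single term. Otherwise put $c=32/\wid_v(f)$.
A non-zero $u\in c(\Delta-\Delta)\cap M$ would lie in $M'$.
The function $\sigma\mapsto\langle\sigma u,v\rangle$ would then be non-zero, integer-valued and bounded by $32$,
contrary to Definition \ref{deflong}. So Lemma \ref{lemval} (3) applies.
\end{proof}

\subsection{Fano systems}

We use the following results of the minimal model program.
They hold over any field of characteristic zero, by running the program Galois-equivariantly
(see \cite{Pro21}).

\begin{theorem}[{Birkar, Cascini, Hacon, McKernan \cite{BCHM10}}]\label{thBCHM}
Let $W$ be a projective $\bQ$-factorial klt variety.\\
{\rm (1)} If $(W,\Delta)$ is klt, $\Delta$ is a big $\bQ$-divisor and $K_W+\Delta$ is pseudo-effective, then
$(W,\Delta)$ has a minimal model on which the log canonical divisor is semiample.\\
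{\rm (2)} Suppose that $K_W$ is not pseudo-effective, and let $\Theta_0,\Theta_1$ be semiample big $\bQ$-divisors.
The $(s_0,s_1)\in[0,1]^2$ for which $K_W+s_0\Theta_0+s_1\Theta_1$ is pseudo-effective form a rational polytope.\\
{\rm (3)} $W$ has a $\bQ$-factorial terminal modification that extracts only divisors with $d_W\le1$.\\
{\rm (4)} If $W$ is terminal and $K_W$ is not pseudo-effective, then there is a birational map,
extracting no divisors, from $W$ to a terminal Mori fiber space.
\end{theorem}

\begin{definition}
Let $R\subsetneq F$ be $G$-fields. Consider a triple $\cL=(\omega,m,L)$, where $\omega\ne0$ is a form of top degree
on $F/R$, $m\ge1$, and $L\subset F$ is a finite-dimensional $R$-subspace such that $L\omega^{-m}$ is $G$-stable.
We identify it with $(\varphi\omega,m,\varphi^mL)$ for $\varphi\in F^\times$. For divisors $\nu$ of $F/R$, put
\[
a(\nu)=d_\omega(\nu)-\frac{\nu(L)}{m},\qquad \cE=\{\nu:a(\nu)\le1\}.
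\]
We call $\cL$ a {\it Fano system} on $F/R$ if\\
(F1) the ratios of elements of $L$ generate $F$ over $R$;\\
(F2) $a(\nu)>0$ for all $\nu$;\\
(F3) every element of $F$ with no pole in $\cE$ lies in $R$.
\end{definition}

For a Fano system we put $\alpha=\min_\nu a(\nu)$.
The minimum exists because $a(\nu)\in\frac1m\bZ$, and $0<\alpha\le1$.
The set $\cE$ is $G$-stable. By (F3), $R$ is algebraically closed in $F$.

For example, let $Y$ be a Fano variety over $R^G$ with canonical singularities and function field $F^G$.
For suitable $m$, the space $H^0(Y_R,-mK_Y)$ is a Fano system with $a=d_Y$ and $\alpha=1$.
If $Y$ is terminal, then $\cE$ is the set of prime divisors of $Y_R$.

\begin{lemma}\label{lemMfs}
Let $\cL$ be a Fano system on $F/R$. There is a terminal Mori fiber space $X\to B$ over $R^G$ with function
field $F^G$ such that every prime divisor of $X_R$ lies in $\cE$.
\end{lemma}
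\begin{proof}
Choose a smooth projective model $W$ of $F^G/R^G$ on which the moving part $H$ of $L$ is free and
$\sum_D(a(D)-1)D=E-\Gamma$ has simple normal crossings.
Here $E,\Gamma\ge0$ have no common component.
For a general $\Theta\sim_\bQ H/m$, the pair $(W,\Gamma+\Theta)$ is klt by (F2), its boundary is big, and
$K_W+\Gamma+\Theta\sim_\bQ E$.

A divisor $\nu$ with center in a component $D$ of $E$ has $a(\nu)\ge a(D)>1$.
So $E$ has Iitaka dimension $0$ by (F3).
The minimal model $W'$ of Theorem \ref{thBCHM} (1) therefore contracts $E$,
and all its prime divisors lie in $\cE$.
This means that $L\omega^{-m}\subset H^0(W'_R,-mK_{W'})$.
Hence $-K_{W'}$ is big and $a\le d_{W'}$.
Now apply Theorem \ref{thBCHM} (3) and (4).
\end{proof}

Let $W$ be a smooth projective $k$-variety with function field $F^G$.
A {\it threshold divisor} on $W$ is a semiample big $\bQ$-divisor $\Theta$ such that $K_W+\Theta$ is
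pseudo-effective but not big.
By Theorem \ref{thBCHM} (1), $K_W+\Theta\sim_\bQ E$ for some $E\ge0$ defined over $k$.
Let $\cO_E$ be the ring of regular functions on $W_K\setminus\mathrm{Supp}\,E$, and let $R(\Theta)$ be its
quotient field.
This is the field of ratios of sections of multiples of $K_W+\Theta$.
So it is independent of $E$ and different from $F$.

\begin{lemma}\label{lemthr}
{\rm (1)} Let $\Theta$ and $E$ be as above, and put $R=R(\Theta)$.
There is a Fano system on $F/R$ with $\alpha=1$ whose set $\cE=\cE(\Theta)$ consists of the prime divisors of
$W_K$ that are trivial on $R$ and not contained in $E$.\\
{\rm (2)} For every $\varphi\in F$ there is a non-zero $r\in\cO_E$ such that each pole of $r\varphi$ on $W_K$
is a component of $E$ or a pole of $\varphi$ belonging to $\cE(\Theta)$.\\
{\rm (3)} Let $\cL$ be a Fano system on $F/R$ with $\alpha=1$. On every sufficiently high model $W$
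there is a threshold divisor $\Theta$ with $R(\Theta)=R$ and $\cE(\Theta)=\cE$.
\end{lemma}
\begin{proof}
The set described in (1) is independent of $E$, because two choices of $E$ differ by a rational multiple of the
divisor of an element of $R$.
A prime divisor that is outside $E$ and non-trivial on $R$ is non-negative on $\cO_E$.
It is therefore positive on some non-zero element of $\cO_E$. This proves (2).

For (1), choose a $G$-invariant form $\Omega=\omega\wedge\omega_R$ of top degree on $F/K$, with $\omega$ and
$\omega_R$ invariant forms of top degree on $F/R$ and $R/K$.
Let $L$ be the $R$-span of the functions $f$ with $\dv(f\Omega^{-m})+mE\ge0$.
These functions define the linear system $|m\Theta|$, which is free and birational for suitable $m$.
So (F1) holds, and
\begin{equation}\label{eqaE}
a(\nu)=d_W(\nu)+\nu(E)
\end{equation}
for every divisor $\nu$ of $F/R$. This gives (F2) and the description of $\cE$. Condition (F3) follows from (2).

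For (3), we may take $\omega$ to be $G$-invariant and choose a basis $f_1,\ldots,f_s\in F^G$ of $L$.
Suppose that $W$ has a morphism $p$ to a projective model $B$ of $R^G$, and that the $f_i$ generate $\cO_W(H)$,
where $H=-\min_i\dv f_i$.
In $E_0=\dv\Omega+H/m$, a prime divisor $D$ dominating $B$ has coefficient $a(D)-1\ge0$.
Choose a very ample effective divisor $N$ on $B$ with $E_0+p^*N\ge0$, and put
\[
\Theta=H/m+2p^*N,\qquad E=E_0+2p^*N.
\]
Then $\Theta$ is semiample and big, $R\subset R(\Theta)$, and \eqref{eqaE} holds.
By \eqref{eqaE}, no element of $\cO_E$ has a pole in $\cE$.
So $R(\Theta)=R$ by (F3), and $\cE(\Theta)=\cE$.
\end{proof}

\subsection{Splitting and merging}

In this subsection, $\cL$ is a Fano system on $F/R$, and $F/F_1$ is a step with $R\subset F_1$.
We normalize $\omega$ as in \eqref{eqomega}.

The step is {\it regular} for $\cL$ if $L\subset A$, or equivalently if every prime of $A$ lies in $\cE$.
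In this case the set of exponents $u$ occurring in $L$ is $G$-stable, and hence stable under $-1$.
For $0\ne v\in M^*$ we have
\begin{equation}\label{eqh}
h(v):=a(\nu_v)=\frac1m\max_u|\langle u,v\rangle|\ge\alpha,
\qquad \wid_v(f)\le2m\,h(v)\quad(0\ne f\in L).
\end{equation}
We say that the step is
\begin{itemize}
\item {\it adapted} if every member of $\cE$ is monomial or a prime of $A$;
\item {\it tame} if it is regular and $a(\nu)\ge a(\bar\nu)+\frac34\delta(\nu)$ for all $\nu$;
\item {\it small} if it is regular and $h(v)\le2\alpha$ for some generating $v$.
\end{itemize}
An adapted step is regular.
Indeed, by (F3) the function $\varphi_\pi$ of \eqref{eqphi} has a pole in $\cE$, and this pole can only be $\pi$.

\begin{lemma}\label{lemcut}
{\rm (1)} Suppose that the step is regular and that $h(v)\le2$ for some $0\ne v\in M^*$.
Split it at $(Gv)^\perp$, unless this lattice is zero.
The resulting top step is tame. It is small if $h(v)\le2\alpha$.\\
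{\rm (2)} A small step is tame and adapted.
\end{lemma}
\begin{proof}
The new top step is regular, and $v$ is generating for it.
Apply Corollary \ref{corwd} to an $f\in L$ with $\bar\nu(f)=\bar\nu(L)$. By \eqref{eqh} we get
\[
a(\nu)\ge a(\bar\nu)+\Bigl(1-\frac{h(v)}{16}\Bigr)\delta(\nu).
\]
This proves (1), and the tameness in (2).

Let $h(v)\le2\alpha$, and let $\nu\in\cE$ be non-monomial.
If $\bar\nu\ne0$, then $a(\nu)\ge\alpha+1-\alpha/8>1$, which is impossible.
So $\bar\nu=0$ and $\delta(\nu)\le8/7$. Hence $\nu$ is a prime of $A$.
\end{proof}

\begin{lemma}\label{lemhull}
Suppose that the step is tame. Let $\widetilde L$ be the $R$-span of the terms of the elements of $L$.
Then $\widetilde\cL=(\omega,m,\widetilde L)$ is a Fano system to which the step is adapted.
If $\alpha<3/4$, then $\widetilde\alpha=\alpha$.
If $\alpha=1$, then $\widetilde\alpha=1$ and $\widetilde\cE=\cE$.
\end{lemma}
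\begin{proof}
Since $\nu(\widetilde L)=\bar\nu(L)$, we have
\[
\widetilde a(\nu)=a(\bar\nu)+\delta(\nu)\ge a(\nu).
\]
So (F1) and (F2) hold, and $\widetilde\cE$ consists of the primes of $A$ and the monomial members of $\cE$.

Suppose that $\varphi$ has no pole in $\widetilde\cE$. Then $\varphi\in A$.
For $\nu\in\cE$, tameness gives $a(\bar\nu)\le1$, and so $\nu(\varphi)\ge\bar\nu(\varphi)\ge0$.
Thus $\varphi\in R$, which proves (F3).

If $\alpha<3/4$, tameness shows that a divisor with $a(\nu)=\alpha$ is monomial.
If $\alpha=1$, it shows that a non-monomial $\nu\in\cE$ has $\bar\nu=0$ and $\delta(\nu)=1$.
\end{proof}

\begin{lemma}\label{lembase}
Suppose that $L$ is spanned by terms $c_ix^{u_i}$ and that $F_1\ne R$.
Let $L^j$ be the span of the products of $j$ elements of $L$.
For a suitable even $j$, the triple $\cL^0=(\omega_1,jm,L^j\cap F_1)$ is a Fano system on $F_1/R$, and
\begin{equation}\label{eqbase}
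a^0(D)=\min_{w\in M^*\otimes\bQ}a(\nu_{D,w}).
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi$ be the polytope of all $(\lambda_i)$ with $\lambda_i\ge0$, $\sum\lambda_i=1$ and $\sum\lambda_iu_i=0$.
It is non-empty, since the set of exponents is symmetric.
Choose $j$ such that $j\Pi$ has integral vertices.
By duality in linear programming,
\[
\max_w\min_i\bigl(D(c_i)+\langle u_i,w\rangle\bigr)
=\min_{\lambda\in\Pi}\sum_i\lambda_iD(c_i)=\frac1j\,D(L^j\cap F_1).
\]
With Lemma \ref{lemval} (1), this gives \eqref{eqbase}, and hence (F2).

As in Lemma \ref{lemhull}, $a(\nu)=a(\bar\nu)+\delta(\nu)$.
So a member of $\cE$ that is non-trivial on $F_1$ has the form $\mu\nu_{D,w}$ with $\mu$ a positive integer, and
\begin{equation}\label{eqmu}
\mu\,a^0(D)\le1.
\end{equation}
Thus (F3) for $\cL$ implies (F3) for $\cL^0$.

Finally, an element of $F_1$ is a ratio of two elements of some $L^i$.
It is then also a ratio of two terms in $L^i$ with the same exponent $u$.
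Multiplying both by a term in $L^i$ with exponent $-u$, we write it as a ratio of elements of $L^{2i}\cap F_1$.
Since $L^2\cap F_1\ne0$ and $F_1/R$ is finitely generated, (F1) holds for all large even $j$.
\end{proof}

The next lemma is the key step.
In the language of Altmann and Hausen \cite{AH06}, it shows that a polyhedral divisor is trivial over
the open orbit of the base.

\begin{lemma}\label{lemmerge}
In Lemma \ref{lembase}, assume that $\alpha^0\le\alpha$.
Let $F_1/F_2$ be a step with $R\subset F_2$ that is small for $\cL^0$.
Then $F/F_1$ and $F_1/F_2$ can be merged into a step $F/F_2$ that is tame for $\cL$.
\end{lemma}
\begin{proof}
Let $A_1$ be the ring of $F_1/F_2$, and let $v$ be a generating vector for it with $h^0(v)\le2\alpha^0$.
Normalize $\omega_1$ as in \eqref{eqomega} for this step.
If $cx^u$ and $c'x^{-u}$ are terms in $L$, then $(cc')^{j/2}\in L^j\cap F_1\subset A_1$. By \eqref{eqh},
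\begin{equation}\label{eqcc}
cc'\in A_1,\qquad \wid_v(cc')\le8m\alpha^0\le 8m\alpha.
\end{equation}

Let $D$ be a prime of $A_1$, defined by $\pi$.
We claim that exactly one member of $\cE$ restricts to a positive multiple of $D$,
and that it is $\nu_{D,w}$ with $w\in M^*$.

By (F3), the function $\varphi_\pi\in F_1$ has a pole $\mu\nu_{D',w}\in\cE$.
By \eqref{eqmu}, $D'\in\cE^0$.
The step $F_1/F_2$ is adapted by Lemma \ref{lemcut} (2), so $D'=D$. This proves existence.
Tameness gives $a^0(D)\ge3/4$, so \eqref{eqmu} forces $\mu=1$ for every such member of $\cE$.
Hence $w$ is integral.
Since $d_{\omega_1}(D)=1$, for integral $w$ the condition $\nu_{D,w}\in\cE$ means that $\nu_{D,w}(L)\ge0$.

Suppose that two distinct integral vectors $w$ and $w'$ satisfy this condition.
By \eqref{eqh}, $L$ contains terms $cx^u$ and $c'x^{-u}$ with $\langle u,w'-w\rangle\ge m\alpha$.
Adding the inequalities
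\[
D(c)+\langle u,w\rangle\ge0,\qquad D(c')-\langle u,w'\rangle\ge0
\]
gives $D(cc')\ge m\alpha$.
But Corollary \ref{corwd} and \eqref{eqcc} give $D(cc')\le m\alpha/4$.
This contradiction proves the claim. Write $\nu_D=\nu_{D,w_D}$ for the divisor obtained.

By uniqueness, $w_D=0$ for all but finitely many $D$.
As $A_1$ is factorial, we may multiply the $x_i$ by elements of $F_1^\times$ so that $w_D=0$ for all $D$.
This changes neither $A$ nor $\omega$. Now
\[
A':=A_1[x_1^{\pm1},\ldots,x_n^{\pm1}]=\{f\in A:\nu_D(f)\ge0\text{ for all primes }D\text{ of }A_1\}.
\]
By the claim, $G$ permutes the $\nu_D$. So $A'$ is $G$-stable.
It defines a step $F/F_2$ that splits into the two given steps, and $L\subset A'$.

It remains to prove tameness. Let $\bar\nu$ and $\delta$ now refer to the merged step.
Choose $cx^u\in L$ with $\bar\nu(cx^u)=\bar\nu(L)$, and choose $c'x^{-u}\in L$ with $c'\neq0$.
Both $c$ and $c'$ lie in $A_1$, so $\wid_v(c)\le8m$ by \eqref{eqcc}.
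Corollary \ref{corwd}, applied to $c\in A'$, gives
\[
\nu(L)\le\nu(cx^u)\le\bar\nu(L)+\frac m4\,\delta(\nu).
\]
This is the required inequality.
\end{proof}

\begin{lemma}\label{lemstd}
Let $F/R$ be a step with $M\otimes\bQ$ irreducible.
Then it is adapted to some Fano system on $F/R$ with $\alpha=1$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the set of shortest non-zero vectors of $M^*$ for a $G$-invariant Euclidean norm.
By irreducibility, $P=\{u:\langle u,v\rangle\ge-1\text{ for all }v\in\Gamma\}$ is bounded.
Take $m$ large such that $mP$ has integral vertices, and let $L$ be spanned by the $x^u$ with $u\in mP\cap M$.
Then $a(\nu)=a(\bar\nu)+\delta(\nu)$, and $h$ is the norm whose unit ball is the convex hull of $\Gamma$.
Thus $h\ge1$ on $M^*\setminus\{0\}$, with equality on $\Gamma$.
So $a\ge1$, and $\cE$ consists of the primes of $A$ and the $\nu_v$ with $v\in\Gamma$.
Conditions (F1)--(F3) follow.
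\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thmain1}}\label{seP1}

We deduce the theorem from the following statement.

\begin{theorem}\label{thind}
Let $\cT$ be a $V$-tower of $F$, and let $\cL$ be a Fano system on $F/R$.\\
{\rm (a)} If $\alpha=1$, then $\cT$ is equivalent to a tower whose top step is $F/R$ and is adapted to $\cL$.\\
{\rm (b)} $\cT$ is equivalent to a tower whose top step $F/F_1$ satisfies $R\subset F_1$ and is small for $\cL$.
\end{theorem}
\begin{proof}
We use induction on the transcendence degree of $F/K$.\\

Step 1. {\it Both assertions hold if $\cT$ is equivalent to a tower whose top step $F/F_1$ has $R\subset F_1$,
is regular, and has $h(v)\le1$ for some $0\ne v\in M^*$.}\\

If $\alpha\ge3/4$, then (b) follows from Lemma \ref{lemcut} (1).
So we may assume that $\alpha=1$ or $\alpha<3/4$.
By the same lemma, we may assume that the top step is tame.

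Replace $\cL$ by the system $\widetilde\cL$ of Lemma \ref{lemhull}.
Suppose that $F_1\ne R$ and $\alpha^0\le\alpha$.
By induction, we may apply (b) to $\cL^0$ and the tower of $F_1$.
Lemma \ref{lemmerge} then merges the two top steps into a tame step.
We repeat this procedure as long as possible.
It terminates, because the transcendence degree of $F_1$ drops each time.

We obtain a tower equivalent to $\cT$, and a Fano system $\cL'$ whose space $L'\supset L$ is spanned by terms
for the top step $F/F_1$.
We have $\alpha'=\alpha$, and either $F_1=R$ or $(\alpha')^0>\alpha$.

If $\alpha=1$, then the second alternative is impossible, and $\cE'=\cE$. This gives (a).

If $\alpha<3/4$, choose a divisor $\nu$ with $a'(\nu)=\alpha$. It is monomial.
It is also trivial on $F_1$, by \eqref{eqbase} when $F_1\ne R$.
So $\nu=\nu_v$ for some $v$, and $h(v)\le h'(v)=\alpha$.
Now Lemma \ref{lemcut} (1) gives (b).\\

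Step 2. {\it Proof of {\rm (a)}.}\\

Assertion (a) depends only on $R$ and $\cE$.
Call a threshold divisor $\Theta$ {\it good} if (a) holds for $R(\Theta)$ and $\cE(\Theta)$.
We may split the top step of $\cT$ so that its lattice is rationally irreducible.
By Lemmas \ref{lemstd} and \ref{lemthr} (3), some model $W$ then carries a good threshold divisor $\Theta_0$
and a threshold divisor $\Theta_1$ corresponding to $\cL$.

The divisor $K_W$ is not pseudo-effective, since $K_W+\Theta_0$ is not big.
Consider the polytope of Theorem \ref{thBCHM} (2).
Its first points on the rays from the origin form a polygonal path from $(1,0)$ to $(0,1)$ with rational vertices.
Every rational point of this path is a threshold divisor.
Let $\Theta'$ and $\Theta''$ be the ends of an edge, and let $\Theta$ be its midpoint.
It suffices to show that $\Theta$ is good if and only if $\Theta'$ is good.

Choose effective divisors $E'\sim_\bQ K_W+\Theta'$ and $E''\sim_\bQ K_W+\Theta''$, and put $E=(E'+E'')/2$.
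For the rest of this step, write $R$, $R'$, $\cE$, $\cE'$ for the objects attached to $\Theta$ and $\Theta'$.
Since $\mathrm{Supp}\,E'\subset\mathrm{Supp}\,E$, we have
\[
R'\subset R,\qquad\cE\subset\cE'.
\]

Suppose that $\Theta$ is good, with adapted top step $F/R$.
All primes of its ring lie in $\cE$.
By (F3), the function $x_1$ has a pole in $\cE$, which must be some $\nu_v$.
These divisors also lie in $\cE'$.
So Step 1 applies to the system of $\Theta'$, and $\Theta'$ is good.

Conversely, suppose that $\Theta'$ is good, with adapted top step $F/R'$, ring $A$ and lattice $M$.
Let $g\in A$ be the product of the prime elements, one for each prime of $A$ that is a component of $E''$.
Let $\Gamma$ be the set of monomial members of $\cE'$ that are not components of $E''$. Put
\[
S=\{\varphi\in A[1/g]:\nu(\varphi)\ge0\text{ for all }\nu\in\Gamma\}.
\]
This is the ring of functions whose poles in $\cE'$ are components of $E''$.
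Clearly $\cO_E\subset S$, and Lemma \ref{lemthr} (2) for $\Theta'$ gives $S\subset R$.
Hence $R$ is the quotient field of $S$.

Suppose that $f/g^i\in S$ with $f\in A$.
The members of $\Gamma$ are monomial, so $t/g^i\in S$ for every term $t$ of $f$ or of $g^i$.
Thus the ratios of these terms lie in $R$, and $f/g^i$ is a rational function of them.
It follows that
\[
R=R'(x^u:u\in M'),\qquad M'=\{u\in M:x^u\in R\}.
\]
The sublattice $M'\neq M$ is $G$-stable. The quotient $M/M'$ is torsion-free, because $R$ is algebraically closed in $F$.
Split the step at $M'$, unless $M'=0$.
A member of $\cE$ lies in $\cE'$ and is trivial on $R$.
It is therefore monomial for $F/R$ or a prime of $RA$.
So $\Theta$ is good.\\

Step 3. {\it Proof of {\rm (b)}.}\\

Take $X\to B$ as in Lemma \ref{lemMfs}, and let $F_1\supset R$ be the function field of $B_R$.
The generic fiber $Y$ is a terminal Fano variety.
It defines a Fano system on $F/F_1$ whose set $\cE_Y$ is contained in $\cE$.
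By (a), $\cT$ is equivalent to a tower with top step $F/F_1$ adapted to this system.
As in Step 2, $\cE_Y$ contains all primes of the ring of this step and some $\nu_v$.
So Step 1 applies to $\cL$.
\end{proof}

{\it Proof of Theorem \ref{thmain1} (1).}

Let $\cT$ and $\cT'$ be $V$-towers of $F\ne K$.
We may assume that the top step $F/R$ of $\cT'$, with ring $A'$, has a rationally irreducible lattice.
Take the Fano system of Lemma \ref{lemstd} for this step.
By Theorem \ref{thind} (a), we may assume that the top step of $\cT$ is also $F/R$ and is adapted to this system.
Let $A$ be its ring. By induction, it suffices to show that $A=A'$.

Every prime $\pi$ of $A$ lies in $\cE$.
Suppose that it is a monomial divisor $\nu_v$ for $A'$.
The only pole of $\varphi_\pi$ in $\cE$ is a simple pole at $\nu_v$.
So $\varphi_\pi\in A'\setminus R$, and a non-zero exponent $u$ of $\varphi_\pi$ satisfies
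$\langle u,\sigma v\rangle\ge-1$ for all $\sigma\in G$.
Since some element of $G$ acts as $-1$, we get $|\langle u,\sigma v\rangle|\le1$ for all $\sigma$.
By irreducibility these integers are not all zero. This contradicts Definition \ref{deflong}.

Hence every prime of $A$ is a prime of $A'$, and so $A'\subset A$.
The variables of $A'$ are then units of $A$, that is, terms.
They generate $F$ over $R$, so their exponents form a basis of the lattice of $A$.
Thus $A=A'$. \qed\\

{\it Proof of Theorem \ref{thmain1} (2).}

If $R$ occurs in a tower, then $F/R$ is purely transcendental.
Conversely, let $F/R$ be rationally connected with $R\ne F$.
Theorem \ref{thBCHM} (4) gives a terminal Mori fiber space over $R^G$ with function field $F^G$.
Apply Theorem \ref{thind} (a) to its generic fiber.
We obtain a $V$-tower with top step $F/F_1$ and $R\subset F_1$.
The extension $F_1/R$ is again rationally connected, and we conclude by induction.

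A ruling or a conic bundle would therefore give a $V$-lattice of rank one.
Its character takes the values $\pm1$, contrary to Definition \ref{deflong}. \qed\\

{\it Proof of Theorem \ref{thmain1} (3).}

Apply Theorem \ref{thind} (a) with $R=K$ to the system of the Fano variety $Y$.
For sufficiently divisible $m$,
\[
H^0(Y_K,-mK_Y)=\{f\omega^{-m}:\nu(f)\ge m(d_\omega(\nu)-1)\text{ for all }\nu\in\cE\}.
\]
The step is adapted, so the functions $f$ in this space are spanned by monomials.
Hence $Y_K$ is the closure of the image of a monomial map. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thmain2}}\label{seP2}

A birational map identifies the $G$-fields $K(T)$ and $K(T')$.
By Theorem \ref{thmain1} (1), the one-step towers defined by $K[T]$ and $K[T']$ are equivalent.
So we look for invariants of a tower that do not change under splitting.\\

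(1) The direct sum of the lattices of the steps, tensored with $\bQ$, is such an invariant.
So is the wedge product of the forms $dx_i/x_i$ over all variables of all steps,
which is well defined up to sign.\\

(2) For a step with ring $A$ and lattice $M$, Hilbert's Theorem 90 shows that $H^1(C,A^\times)$ embeds in the
finite group $H^1(C,M)$.
We claim that the product of the numbers $|H^1(C,A^\times)|$ over all steps is an invariant.

Split a step $F/F_1$ into $F/F'$ and $F'/F_1$, with rings $A''$ and $A'$.
Let $M''$ be the lattice of $F/F'$. There are exact sequences
\[
1\to A'^\times\to A^\times\to M''\to0,\qquad 1\to F'^\times\to A''^\times\to M''\to0,
\]
and the second is the push-out of the first.
Since $V^C=0$, we have $(M'')^C=0$. The first sequence therefore gives
\[
|H^1(C,A^\times)|=|H^1(C,A'^\times)|\cdot\bigl|\ker\bigl(H^1(C,M'')\to H^2(C,A'^\times)\bigr)\bigr|.
\]
The second gives
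\[
H^1(C,A''^\times)=\ker\bigl(H^1(C,M'')\to H^2(C,F'^\times)\bigr).
\]
The group $F'^\times/A'^\times$ is the permutation module on the primes of $A'$, so its first cohomology vanishes.
Hence $H^2(C,A'^\times)\to H^2(C,F'^\times)$ is injective, and the two kernels coincide.
This proves the claim.

For the torus $T$ we have $K[T]^\times=K^\times\oplus M$, so the invariant is $|H^1(C,M)|$.
Finally, $V^G=0$ and $\mathrm{Pic}\,T=H^1(G,M)$.\\

(3) By Ono's formula \cite{Ono63}, the Tamagawa number of $T$ is $|H^1(G,M)|$ divided by the order of
the Tate--Shafarevich group of $T$.
That group depends only on $[M]^{fl}$ (see \cite{CTS77}, \cite{San81}).
So (3) follows from (2) and Theorem \ref{thVos}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Proposition \ref{prop1}}\label{seP3}

We have $\tau_{ij}^2=\gamma_i\gamma_j$, $\tau_{ij}^4=-1$ and $\tau_{ij}+\tau_{ij}^{-1}=\sqrt2$.
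So $-1\in G_0$, and $V_0$ is an algebra over $\bQ(\sqrt2)$.
Let $P$ be the normal subgroup of $G_0$ generated by the $\gamma_i\gamma_j$.

Suppose that $V_0$ is not long.
Then there is a non-zero $\bQ$-linear form $\lambda$ on $V_0$ whose values on $G_0$ are integers of absolute
value at most $32$.\\

Step 1. {\it A linear form with no zero on a coset of $P$.}\\

Put $y(g)=\lambda(\sqrt2\,g)+\sqrt2\,\lambda(g)$. This is a non-zero $\bQ(\sqrt2)$-linear form.
Since $\sqrt2\,g=g\tau_{12}+g\tau_{12}^{-1}$, its values on $G_0$ lie in $\bZ[\sqrt2]$.
These values and their conjugates have absolute value less than $2^7$.
After dividing $y$ by a power of $\sqrt2$, we may also assume that $y(g_0)\not\equiv0\pmod{\sqrt2}$ for some
$g_0\in G_0$. By linearity,
\begin{equation}\label{eqspin}
\sqrt2\,y(g\tau_{ij}^{\pm1})=y(g)\pm y(g\gamma_i\gamma_j).
\end{equation}
So $y$ is constant modulo $\sqrt2$ on $g_0P$, and has no zero there.
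A non-zero element of $\bZ[\sqrt2]$ has norm at least $1$ in absolute value.
Hence $|y|>2^{-7}$ on all of $g_0P$.\\

Step 2. {\it Suppose that $|y|\ge b$ on a subset $\Omega$ of density at least $\varepsilon$ in a coset of $P$,
and that $n\ge2/\varepsilon$.
Then $|y|\ge\sqrt2\,b$ on a subset of density at least $\varepsilon^2/4$ in a coset of $P$.}\\

Let $\eta\ge\varepsilon$ be the density of $\Omega$, and put $\Omega_i=\Omega\gamma_1\gamma_i$ for $1\le i\le n$.
By the Cauchy--Schwarz inequality, the densities of the $n^2$ sets $\Omega_i\cap\Omega_j$ have sum at least
$n^2\eta^2$.
So for some $i\ne j$ the density is at least $\eta^2-\eta/n\ge\varepsilon^2/2$.

Now $\gamma_1\gamma_i(\gamma_1\gamma_j)^{-1}=\pm\gamma_i\gamma_j$.
Thus $|y(g)|\ge b$ and $|y(g\gamma_i\gamma_j)|\ge b$ for all $g$ in a set of density at least $\varepsilon^2/2$.
For each such $g$, one of the two signs in \eqref{eqspin} gives $|y(g\tau_{ij}^{\pm1})|\ge\sqrt2\,b$.
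The same sign works for at least half of them. This proves the assertion.\\

Step 3. Start with the coset of Step 1 and apply Step 2 repeatedly.
After $i$ applications the density is at least $4^{1-2^i}$.
Our bound on $n$ therefore allows $28$ applications.
We obtain a value with $|y|\ge2^{14}\cdot2^{-7}=2^7$, a contradiction. So $V_0$ is long.

Finally, take a function on $G_0\times H$ as in Definition \ref{deflong} (ii) for $V_0\otimes U$.
Restrict it to a coset of $G_0$ on which it is non-zero.
The restriction is a function of the same kind for $V_0$. Hence $V_0\otimes U$ is long. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{thmain3}}\label{seP4}

Take $G_0$ and $V_0$ as in Proposition \ref{prop1}, and a prime $\ell$ not dividing $|G_0|$.
Let $H=(\bZ/\ell\bZ)^2$, and let $H_0,\ldots,H_\ell$ be its subgroups of order $\ell$. Put $G=G_0\times H$.
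Define $H$-lattices $I_1$ and $I_2$ by the augmentation sequences $0\to I_i\to Q_i\to Q_i'\to0$, where
\[
Q_1=\bZ[H],\quad Q_1'=\bZ,\qquad Q_2=\bigoplus_{j=0}^\ell\bZ[H/H_j],\quad Q_2'=\bZ^{\ell+1}.
\]
Both $I_1\otimes\bQ$ and $I_2\otimes\bQ$ are isomorphic to the sum $U$ of the non-trivial irreducible
$\bQ[H]$-modules.

By Artin's induction theorem, there are a non-zero $V_0$-lattice $\Lambda$ and finite $G_0$-sets $X$, $Y$ with
$(\Lambda\otimes\bQ)\oplus\bQ[X]\simeq\bQ[Y]$. Put
\[
M_1=\Lambda\otimes I_1,\qquad M_2=\Lambda\otimes I_2.
\]
These lattices are rationally isomorphic.
They are $V$-lattices for the long module $V=V_0\otimes U$.\\

Step 1. {\it After replacing $\Lambda$ by a direct sum of copies of itself, $[M_1]^{fl}=[M_2]^{fl}$.}\\

Choose flabby resolutions $0\to M_i\to P_i\to Z_i\to0$.
Write $\simeq_p$ for isomorphism after tensoring with $\bZ_p$.
Rationally isomorphic lattices over a group of order prime to $p$ are isomorphic over $\bZ_p$.
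Also, $\mathrm{Ext}^1$ vanishes from a flabby lattice to a direct summand of a permutation lattice,
and such summands are flabby \cite[Section 1]{CTS77}.
So Schanuel's lemma applies to resolutions of this kind over $\bZ_p$.

For $p\ne\ell$ we have $M_1\simeq_pM_2$. Therefore
\begin{equation}\label{eqp}
Z_1\oplus P_2\simeq_pZ_2\oplus P_1.
\end{equation}
At $\ell$ we have $\Lambda\oplus\bZ[X]\simeq_\ell\bZ[Y]$.
So $\Lambda\otimes Q_i$ and $\Lambda\otimes Q_i'$ are summands of permutation lattices over $\bZ_\ell$. Hence
\[
Z_i\oplus(\Lambda\otimes Q_i)\simeq_\ell P_i\oplus(\Lambda\otimes Q_i')\qquad(i=1,2).
\]
With $S_1=Q_1\oplus Q_2'$ and $S_2=Q_2\oplus Q_1'$, this gives
\begin{equation}\label{eql}
Z_1\oplus P_2\oplus(\Lambda\otimes S_1)\simeq_\ell Z_2\oplus P_1\oplus(\Lambda\otimes S_2).
\end{equation}
Note that $S_1\simeq_pS_2$ for $p\ne\ell$. By \eqref{eqp} and \eqref{eql}, the lattices
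\begin{align*}
B_1&=Z_1\oplus P_2\oplus(\bZ[Y]\otimes S_1)\oplus(\bZ[X]\otimes S_2),\\
B_2&=Z_2\oplus P_1\oplus(\bZ[Y]\otimes S_2)\oplus(\bZ[X]\otimes S_1)
\end{align*}
are isomorphic over $\bZ_p$ for every prime $p$.

By the Roiter--Jacobinski theorem \cite[Section 31]{CR81}, $B_1\oplus\bZ[G]\simeq B_2\oplus J$
for a locally free lattice $J$.
The locally free class group of $\bZ[G]$ is finite, so $J^b$ is stably free for some $b\ge1$.
Thus $[M_1^b]^{fl}=[M_2^b]^{fl}$.
We replace $\Lambda$ by $\Lambda^b$. Then $T_1$ and $T_2$ are stably birational by Theorem \ref{thVos}.\\

Step 2. {\it The products are pairwise non-birational.}\\

We have $V^H=0$, so Theorem \ref{thmain2} (2) applies with $C=H$.
The augmentation sequences give
\[
H^1(H,I_1)\simeq\bZ/\ell^2\bZ,\qquad H^1(H,I_2)\simeq(\bZ/\ell\bZ)^{\ell+1}.
\]
Let $\rho$ be the rank of $\Lambda$. Then
\[
\bigl|H^1(H,M_1^{\,i}\oplus M_2^{\,n-i})\bigr|=\ell^{\,\rho(2i+(\ell+1)(n-i))}.
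\]
These numbers are distinct for $0\le i\le n$.
Hence no two of the tori $T_1^{\,i}\times T_2^{\,n-i}$ are birational. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
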